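\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[hmargin=2.5cm,vmargin=30mm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Sp{\operatorname{Sp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sys{\operatorname{sys}}
\def\MMM{\mathcal{M}}
\def\NNN{\mathcal{N}}
\def\QQQ{\mathcal{Q}}
\def\KKK{\mathcal{K}}
\def\TTT{\mathcal{T}}
\def\Tsurf{\mathrm{T}}
\def\Xsurf{\mathrm{X}}
\def\eps{\varepsilon}

\title{Escape to infinity in periodic wind-tree models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the billiard in the plane with a parallelogram scatterer of angle $p\pi/N$ at each point of a lattice. For typical tables and almost every direction, we prove that the flow is recurrent when $N$ is even, and that almost every trajectory goes to infinity when $N$ is odd. In the odd case the distance at time $T$ oscillates between $T^{\lambda_3}$ and $T^{\lambda_2}$, where $\lambda_2>\lambda_3>0$ are Lyapunov exponents. The proof rests on a sharp lower bound, valid at all large times, for the deviations of linear flows on an individual translation surface.
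\end{abstract}

\section{Introduction}

In the wind-tree model of P.~and T.~Ehrenfest \cite{EhEh}, a particle travels in the plane at unit speed and is reflected by identical parallel scatterers. We consider the periodic version, due to J.~Hardy and J.~Weber \cite{HaWe}, with parallelograms in place of rectangles. Let $\Lambda\subset\R^2$ be a lattice. Let $P$ be a parallelogram centered at the origin with an angle $p\pi/N$, where $0<p<N$ are coprime. The translates of $\rho P$ by $\Lambda$ are pairwise disjoint for $\rho$ in a maximal interval $(0,\rho_0)$. We write $\Tsurf(\rho)$ for their complement and $\phi^\theta_T(x)$ for the position at time $T$ of a particle which leaves $x$ in direction $\theta$.

For rectangles aligned with $\Z^2$, V.~Delecroix, P.~Hubert and S.~Leli\`evre \cite{DHL} proved that in almost every direction the upper limit of $\log |\phi^\theta_T(x)-x|/\log T$ is $2/3$. Upper limits for other right-angled tables are studied in \cite{DZ,Fou}. In spite of these long excursions, the particle comes back. Following partial results in \cite{HLT,CG}, A.~Avila and P.~Hubert \cite{AH} proved that the rectangular model is recurrent in almost every direction, and K.~Fr\k{a}czek and P.~Hubert \cite{FH} extended this to other lattices. The divergent directions found by V.~Delecroix \cite{De} form a null set. Periodic dispersing billiards with finite horizon are recurrent too \cite{Co,Sc}. One might thus expect every doubly periodic billiard to be recurrent, like the planar random walk. We show that this is false, and that for parallelograms the answer depends on the parity of $N$.

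Let $G$ be the dihedral group of order $2N$ generated by the linear reflections in the sides of $P$. We say that $(\Lambda,P)$ is \emph{in general position} if $\Lambda$ has a basis $e_1,e_2$ such that
\begin{itemize}
\item no element of $G\setminus\{\pm1\}$ sends $e_1$ or $e_2$ to a vector parallel to a vector of $\Lambda$;
\item if $N=3$, one coordinate of $e^{2i\pi/3}e_1$ in this basis is irrational and not Liouville.
\end{itemize}
Almost every pair is in general position. If $N$ is odd, then $(\Z^2,P)$ is in general position for all but countably many orientations of $P$.

\begin{theorem}\label{thm:billiard}
Let $N\ge3$ and let $(\Lambda,P)$ be in general position. The following holds for every sufficiently small $\rho$, and for every $\rho$ outside a discrete subset of $(0,\rho_0)$.
\begin{enumerate}
\item If $N$ is even, the billiard flow in $\Tsurf(\rho)$ is recurrent in almost every direction.
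\item If $N$ is odd, then for almost every $\theta$ and almost every $x$
\[
\liminf_{T\to\infty}\frac{\log |\phi^\theta_T(x)-x|}{\log T}=\lambda_3,
\qquad
\limsup_{T\to\infty}\frac{\log |\phi^\theta_T(x)-x|}{\log T}=\lambda_2 .
\]
Here $1>\lambda_2>\lambda_3>0$ are the second and third Lyapunov exponents of the hyperelliptic locus over $\QQQ(4N-2p-2,\,2N+2p-2,\,-1^{6N})$. In particular, almost every trajectory goes to infinity.
\end{enumerate}
\end{theorem}

For instance, small rhombi of angle $\pi/3$, generically oriented and placed at the integer points, give a transient billiard.

Unfolding turns the displacement of the particle into a pairing $\langle f,\gamma^\theta_T(x)\rangle$ on a compact translation surface $(X,\omega)$. Here $f$ is a pair of cohomology classes, and $\gamma^\theta_T(x)$ is a piece of trajectory of length $T$ closed up by a bounded path. Unfoldings form a null set in moduli space, so we need a statement about a given surface.

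Let $\TTT\subset H^1(X;\R)$ be the plane spanned by $\Re\omega$ and $\Im\omega$. Its symplectic orthogonal $H^1_0(X)$ consists of the classes \emph{without drift}. We call $X$ \emph{Diophantine} if there is $C$ such that every rank two sublattice $W\subset H^1(X;\Z)$, of covolume $\|W\|$, spans a plane at distance at least $C^{-1}\|W\|^{-C}$ from $\TTT$. We say that $X$ has \emph{full rank} if its $\GL^+(2,\R)$-orbit closure is a component of a stratum or a hyperelliptic locus. The positive Lyapunov exponents of this orbit closure are denoted $1=\lambda_1>\lambda_2>\dots>\lambda_g$.

\begin{theorem}\label{thm:surface}
Let $X$ be a Diophantine translation surface of genus $g$ and full rank. Let $f=(f_1,\dots,f_d)$ be linearly independent classes in $H^1_0(X)$. Assume that
\[
\lambda_2+\dots+\lambda_{k+1}>1\qquad\text{for some } k\le\min(d,g-1).
\]
Then for almost every $\theta$ and almost every $x\in X$
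\[
\liminf_{T\to\infty}\frac{\log|\langle f,\gamma^\theta_T(x)\rangle|}{\log T}\ \ge\ \lambda_{k+1},
\]
with equality if $\lambda_2+\dots+\lambda_k<1$. The upper limit is $\lambda_2$.
\end{theorem}

The Diophantine hypothesis cannot be removed (Section~\ref{sec:baire}). The value of the upper limit belongs to the theory of deviations of A.~Zorich \cite{Zo} and G.~Forni \cite{Fo}, in the form given in \cite{DHL}. That theory produces some times at which the pairing is large. The content of Theorem~\ref{thm:surface} is that it is large at all large times.

The proof has three parts. We first treat a generic surface, with $f$ replaced by unstable Oseledets classes. Moving the surface along its unstable manifold adds a linear drift to the curve $T\mapsto\langle f,\gamma_T\rangle$, which allows a transversality argument in the manner of \cite{Fa}. We deduce that the curve has a large overlap with very few of its translates. This statement is inspired by the flattening theorems of M.~Hochman \cite{Ho} and P.~Shmerkin \cite{Sh}, although we do not use them. It is expressed by a submultiplicative quantity, and therefore passes to almost every direction on $X$. Next, a height function of the kind introduced in \cite{EMaMo,BQ} shows that distinct short integer cycles have well separated pairings with $f$. Finally, frequent returns force the direction to be close to the holonomy of one of very few cycles, which is unlikely.

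Section~\ref{sec:background} states the results that we quote. In Section~\ref{sec:unfolding} we unfold the billiard. In Section~\ref{sec:moduli} we find the orbit closure of the unfolding and deduce Theorem~\ref{thm:billiard} from Theorem~\ref{thm:surface}. Sections~\ref{sec:generic}--\ref{sec:escape} prove Theorem~\ref{thm:surface}.

\tableofcontents

\section{Background}\label{sec:background}

By \cite{EM,EMM}, a $\GL^+(2,\R)$-orbit closure $\MMM$ is locally a finite union of linear subspaces in period coordinates. Its area one locus carries an ergodic $\SL(2,\R)$-invariant probability measure $\mu$ in the Lebesgue class. The \emph{rank} of $\MMM$ is half the dimension of the image of its tangent space in absolute cohomology. A \emph{hyperelliptic locus} is the set of orientation covers of a stratum $\QQQ(d_1,\dots,d_n)$ of genus zero. Two cylinders are \emph{$\MMM$-parallel} if they are parallel and remain so on nearby surfaces of $\MMM$. We pass to finite covers to remove orbifold points when needed.

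\begin{theorem}\label{thm:closures}
Let $\MMM$ be an orbit closure in genus $g$.
\begin{enumerate}
\item \cite{Wr} If a cylinder is $\MMM$-parallel to no other cylinder, the class dual to its core curve lies in the image of the tangent space.
\item \cite[Theorem 1.4]{MW1} The ratios of circumferences of $\MMM$-parallel cylinders take finitely many values.
\item \cite{AW} If the rank is at least $g/2+1$, then $\MMM$ is a component of a stratum or the locus of orientation covers of a component of a stratum of quadratic differentials.
\item \cite[Theorem 1.5]{EFW} Each stratum contains a finite list of orbit closures such that any $\MMM$ in the stratum is in the list, or lies in a rank two member of the list, or consists of branched covers of tori.
\end{enumerate}
\end{theorem}

Components of strata and hyperelliptic loci have rank $g$. We use the matrices
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad a=g_{\log2},\qquad h_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad ah_u=h_{4u}a .
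\]
The vertical flow of $h_uX$ is the flow of $X$ in direction $(-u,1)$. We identify the cohomology groups of the surfaces in an orbit, and we identify homology with cohomology by duality. The Hodge norm at $Y$ is written $\|\cdot\|_Y$. It changes by a factor at most $2$ under $a$, and at most $2$ under $h_u$ for $|u|\le1$.

\begin{theorem}\label{thm:exponents}
Let $\MMM$ be a component of a stratum or a hyperelliptic locus.
\begin{enumerate}
\item \cite{AV,BDG} The Lyapunov spectrum is simple: $1=\lambda_1>\dots>\lambda_g>0$.
\item \cite{EKZ} For the hyperelliptic locus over $\QQQ(d_1,\dots,d_n)$ one has $\lambda_1+\dots+\lambda_g=\frac14\sum_{d_j\text{ odd}}\frac1{d_j+2}$.
\item \cite{CE} If $X$ has area one and orbit closure $\MMM$, then $h_uX$ is Birkhoff and Oseledets generic for $\mu$ for almost every $u$.
\item \cite{EFW} The algebraic hull of the Kontsevich--Zorich cocycle is $\Sp(\TTT)\times\Sp(H^1_0)$.
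\item \cite[Theorem 1.3]{BEW} Let $E$ be a continuous $\SL(2,\R)$-invariant subbundle of $\bigwedge^iH^1$ with no proper measurable invariant subbundle. A measure on $\mathbb P(E)$ which projects to $\mu$ and is invariant under all $g_t$ and $h_u$ is carried by the top Oseledets space.
\end{enumerate}
\end{theorem}

By item 4, item 5 applies to the irreducible summands of $\bigwedge^iH^1$ under $\Sp(\TTT)\times\Sp(H^1_0)$. These are mutually orthogonal, and each is the product of an exterior power of $\TTT$ with the primitive part of an exterior power of $H^1_0$. The norm is constant on the trivial summands. Every other summand $E$ has top exponent $\lambda(E)\ge\lambda_2$.

Each $a^R$ is ergodic for $\mu$. Hence the sequence $a^{Rn}Y$ equidistributes whenever $Y$ is Birkhoff generic. In particular the length $\sys$ of the shortest saddle connection satisfies $\sys(a^nY)=2^{o(n)}$.

We also use the following elementary estimates on a surface of area one with $\sys\ge r$, where $r\le1/2$. The diameter is $O(1/r)$. A harmonic form of norm one has integral $O((1+\ell)/r)$ along a path of length $\ell$. Consequently the unimodular lattice $H^1(Y;\Z)$ is generated by classes of norm at most $r^{-C}$, and all its sublattices have covolume at least $r^{C}$, with $C$ depending only on the genus.

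\section{From the billiard table to a compact surface}\label{sec:unfolding}

Let $\Xsurf(\rho)$ be the quotient of $(\Tsurf(\rho)/\Lambda)\times G$ obtained by gluing $(z,r)$ to $(z,r_0r)$ whenever $z$ lies on a side whose reflection is $r_0$. The charts $(z,r)\mapsto r^{-1}z$ make it a translation surface. The map $\pi(z,r)=z$ sends its linear flows to billiard trajectories.

The displacement of the particle is the integral of $\pi^*(dx,dy)$. Let $f=(f_1,f_2)$ be the class of this form. Its components are independent, and they have no drift because $\sum_{r\in G}r=0$.

\begin{lemma}\label{lem:unfolding}
Put $n_1=2N-p-1$ and $n_2=N+p-1$. The surface $\Xsurf(\rho)$ has genus $3N-1$ and lies in the hyperelliptic locus over $\QQQ(2n_1,2n_2,-1^{6N})$.
\end{lemma}

\begin{proof}
The table has two corners of angle $(2N-p)\pi/N$ and two of angle $(N+p)\pi/N$. Each gives a single point of $\Xsurf(\rho)$, so the zeros have orders $n_1,n_1,n_2,n_2$, and $g=3N-1$. The involution $\iota(z,r)=(-z,r)$ has derivative $-1$ and exchanges the zeros in pairs. It fixes the three points of order two of $\R^2/\Lambda$ in each of the $2N$ copies. It therefore has $2g+2$ fixed points and is hyperelliptic.
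\end{proof}

If $N$ is even, then $-1\in G$. The map $\sigma(z,r)=(-z,-r)$ is then a translation automorphism without fixed points, and $\sigma^*f=-f$. The quotient $\Xsurf(\rho)/\sigma$ has genus $3N/2$. The involution $\iota$ descends to it and fixes its two zeros, so it lies in the hyperelliptic locus over $\QQQ(n_1-1,n_2-1,-1^{3N})$. We put
\[
\Xsurf'(\rho)=\Xsurf(\rho)/\sigma\quad\text{for $N$ even},\qquad \Xsurf'(\rho)=\Xsurf(\rho)\quad\text{for $N$ odd}.
\]

\begin{lemma}\label{lem:dioph}
If $N$ is odd and $(\Lambda,P)$ is in general position, then $\Xsurf(\rho)$ is Diophantine.
\end{lemma}

\begin{proof}
The absolute periods contain $r\Lambda$ for all $r\in G$. Let $\zeta=e^{2i\pi/N}$. There are periods $w_1,w_2,w_3$, with $w_1,w_2$ independent, such that one coordinate $\xi$ of $w_3$ in the basis $w_1,w_2$ is irrational and not Liouville. For $N=3$ take $e_1,e_2,\zeta e_1$. For $N\ge5$ take $e_1,\zeta e_1,\zeta^2e_1$, for which $\xi=2\cos(2\pi/N)$. The number $\xi$ is a ratio of two Pl\"ucker coordinates of $\TTT$. A lattice $W$ at small distance $\eps$ from $\TTT$ therefore gives a rational number with denominator $O(\|W\|)$ within $O(\eps)$ of $\xi$.
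\end{proof}

\section{Orbit closure and Lyapunov exponents}\label{sec:moduli}

\subsection{The orbit closure of the unfolding}

We bound the rank from below using cylinders, as is done for other wind-tree models in \cite{Fou}.

\begin{proposition}\label{prop:closure}
Let $N\ge3$ and let $(\Lambda,P)$ be in general position. For all small $\rho$, and for all $\rho$ outside a discrete subset of $(0,\rho_0)$, the orbit of $\Xsurf'(\rho)$ is dense in its hyperelliptic locus.
\end{proposition}

\begin{proof}
Let $g'$ be the genus of $\Xsurf'(\rho)$ and fix an orbit closure $\NNN$. We claim that if $\Xsurf'(\rho)\in\NNN$ and $\rho$ is small in terms of $\NNN$, then $\NNN$ has rank at least $g'/2+1$.

Let $e\in\{e_1,e_2\}$ and $r\in G$. The trajectories of the copy $r$ which are parallel to $e$ and avoid the scatterer form a cylinder $C(r,e)$. Consider a cylinder of $\Xsurf'(\rho)$ which is $\NNN$-parallel to the image of $C(r,e)$. By Theorem~\ref{thm:closures}(2), its core gives a closed billiard trajectory in $\Tsurf(\rho)/\Lambda$ whose length is bounded independently of $\rho$. The directions of this trajectory lie in the finite set $\pm Ge$.

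Suppose that it has a collision. Each free flight joins two different scatterers, so it is within $O(\rho)$ of a nonzero lattice vector of bounded length. For small $\rho$ it is thus parallel to a lattice vector, and by general position it is parallel to $e$. Two consecutive flights then give a reflection $r_0\in G$ with $r_0e=\pm e$, which is excluded. Hence there is no collision. The trajectory stays in one copy and is parallel to a lattice vector, so it lies in $C(\pm r,e)$.

For $N$ odd we have $-r\notin G$, and for $N$ even $\sigma$ exchanges $C(r,e)$ and $C(-r,e)$. In both cases Theorem~\ref{thm:closures}(1) applies to the image of $C(r,e)$. The cores of $C(r,e_1)$ and $C(r,e_2)$ meet once, and cores in different copies are disjoint. So the rank is at least $2N$ for $N$ odd, and at least $N$ for $N$ even. As $g'=3N-1$ and $g'=3N/2$ respectively, the claim follows.

Now consider the finitely many members $\NNN$ of the list in Theorem~\ref{thm:closures}(4) whose rank is less than $g'/2+1$. They include the members of rank two. The periods of $\Xsurf'(\rho)$ are affine in $\rho$, so the set of $\rho$ with $\Xsurf'(\rho)\in\NNN$ is either discrete or equal to $(0,\rho_0)$. By the claim it is discrete and bounded away from $0$. We discard these values of $\rho$. The surface $\Xsurf'(\rho)$ does not cover a torus, because $\Lambda$ and $\zeta\Lambda$ are not commensurable. Its orbit closure thus has rank at least $g'/2+1$.

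Apply Theorem~\ref{thm:closures}(3). If the orbit closure is a component of a stratum, we are done. Otherwise it is a locus of orientation covers, with an involution $\iota'$. If $\iota'\ne\iota$, then $\iota\iota'$ is a nontrivial translation involution and the rank is the genus of the quotient by it. This genus is at most $(g'+1)/2$, a contradiction. So $\iota'=\iota$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:billiard}}

Let $\rho$ be as in Proposition~\ref{prop:closure}.

\emph{The odd case.} By Theorem~\ref{thm:exponents}(2) the sum of the positive exponents is $6N/4=(g+1)/2$. The numbers $\lambda_2,\dots,\lambda_g$ therefore have mean exactly $1/2$. They are distinct and there are more than two of them, so
\[
\lambda_2+\lambda_3>1 .
\]
By Lemma~\ref{lem:dioph}, Theorem~\ref{thm:surface} applies with $d=k=2$. Since $\lambda_2<1$, it gives both limits.

\emph{The even case.} We use the criterion of Avila and Hubert \cite[Proposition 2]{AH}. Take a vertical cylinder, cut its boundary circles into $n_1+1$ and $n_2+1$ arcs, and fold each arc in two. The result lies in $\QQQ(n_1-1,n_2-1,-1^{3N})$, and the cylinder separates its two zeros. For almost every $\theta$, the Teichm\"uller geodesic of $\Xsurf'(\rho)$ in direction $\theta$ accumulates on the orientation cover of this sphere, along times $t_n\to\infty$. Hence $\Xsurf'(\rho)/\iota$ contains cylinders which separate the zeros. Their areas are bounded below, their circumferences are comparable to $e^{t_n}$, and their directions are within $o(e^{-2t_n})$ of $\theta$.

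The core of such a cylinder has a closed lift to $\Xsurf'(\rho)$. It has no closed lift to $\Xsurf(\rho)/\iota$, which is the double cover of the sphere branched at the two zeros. So the preimage in $\Xsurf(\rho)$ of the closed lift is a single $\sigma$-invariant closed geodesic. Since $\sigma^*f=-f$, this geodesic is closed in the table as well.

Thus a set of points of measure bounded below returns within $o(1)$ of its initial position at a time comparable to $e^{t_n}$. The set of points which do not go to infinity therefore has positive measure in $\Xsurf(\rho)$. It is invariant, so it has full measure by ergodicity \cite{KMS}, and the flow is recurrent. \qed

\section{Overlaps on generic surfaces}\label{sec:generic}

From now on $\MMM$ is a component of a stratum or a hyperelliptic locus. We fix $k\le g-1$ with
\[
s:=\lambda_2+\dots+\lambda_{k+1}>1,\qquad \kappa:=\min\big(1,(s-1)/2\big).
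\]
In particular $g\ge3$. The Lebesgue measure of a set $E$ is written $|E|$.

\subsection{Curves, scales and overlaps}

Let $F\subset H^1(Y;\R)$ have dimension $k$. A \emph{primitive} of $F$ is a continuous map $\Psi$ from the universal cover $\widetilde Y$ to the dual $F^*$ such that $\Psi(\gamma\cdot x)=\Psi(x)+\langle\cdot,\gamma\rangle$. An example is the primitive $\Theta_Y$ of the harmonic representatives.

A \emph{curve} is a map $c(t)=\Psi(\phi_tx)-\Psi(x)$, $t\in\R$, where $\phi_t$ is the vertical flow and the leaf of $x$ is nonsingular. A sequence of \emph{scales} is a sequence of symmetric convex bodies $B_j\subset F^*$ such that $B_j\subset B_{j+1}\subset 2B_j$ and $c(t)\in B_j$ for all curves and all $|t|\le2^j$. Let $|\cdot|_j$ be the norm with unit ball $B_j$.

For two curves $c,c'$ and $i\le j$, let $\nu^{i,j}_{c,c'}$ be the image of $2^{-i-j}\,dt\,dt'$ on $[0,2^j]^2$ under $(t,t')\mapsto c'(t')-c(t)$. For $q\ge2$ put
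\[
I_q(\nu,B)=\int\nu(z+B)^{q-1}d\nu(z),\qquad Z_q(i,j)=\sup_{c,c'}I_q(\nu^{i,j}_{c,c'},B_i).
\]
By John's theorem we can tile $F^*$ by translates of a parallelepiped $Q$ with $Q-Q\subset B\subset C(Q-Q)$, where $C$ depends only on $k$. We call the tiles \emph{$B$-cells}. For $K\ge1$,
\begin{equation}\label{eq:cells}
\sum_Q\nu(Q)^q\le I_q(\nu,KB)\le C(K,k,q)\sum_Q\nu(Q)^q .
\end{equation}
In particular $I_q(\nu,B)$ changes by a bounded factor if mass is moved by vectors of $KB$.

\begin{lemma}\label{lem:submult}
We have $Z_q(i,j)\le2^{q(j-i)}$, and $Z_q(i,l)\le C(k,q)\,Z_q(i,j)Z_q(j,l)$ for $i\le j\le l$.
\end{lemma}

\begin{proof}
The first bound holds because $\nu^{i,j}$ has mass $2^{j-i}$. For the second, cut $[0,2^l]^2$ into squares $S$ of side $2^j$. Then $\nu^{i,l}=2^{j-l}\sum_S\nu_S$, where $\nu_S$ is a translate of some $\nu^{i,j}$ and is supported in a set $z_S+2B_j$. Let $n_S$ be the number of $S'$ with $z_{S'}-z_S\in5B_j$. H\"older's inequality gives, for each $B_i$-cell,
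\[
\nu^{i,l}(Q)^q\le2^{(j-l)q}\sum_Sn_S^{q-1}\nu_S(Q)^q .
\]
Sum over $Q$, and use $2^{(j-l)q}\sum_Sn_S^{q-1}\le I_q(\nu^{j,l},9B_j)$ together with \eqref{eq:cells}.
\end{proof}

\subsection{The curves of a generic surface}

Let $Y$ be $\mu$-generic, and let $U_i$ be the sum of its Oseledets lines of exponents $\lambda_1,\dots,\lambda_i$. Thus $U_1=\R\Im\omega$. Put $F(Y)=U_{k+1}\cap H^1_0$, and let $y$ be a primitive of $\Im\omega$ on $\widetilde Y$.

For $i\le g$, every $f\in U_i$ has a continuous primitive $\Psi_f$ which is constant on horizontal leaves. As a local function of $y$, it is H\"older of every exponent less than $\lambda_i$. These functions are the finitely additive measures of A.~Bufetov \cite{Bu}; see also \cite{MMY}.

We recall the construction. Let $\Theta_n$ be the harmonic primitive of $f$ on $a^{-n}Y$, normalised at a base point. By the estimates of Section~\ref{sec:background}, both $\sup|\Theta_{n+1}-\Theta_n|$ and the variation of $\Theta_n$ on a path of bounded length in $a^{-n}Y$ are at most $2^{-\lambda_in+o(n)}$. So $\Theta_n$ converges, and the limit has the required properties. The primitive is unique up to a constant because the horizontal foliation is minimal.

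In this section $\Psi$ is the resulting primitive of $F(Y)$. For $j\in\Z$, the scale $B_j$ is the closed convex hull of all $\pm c(t)$ with $|t|\le2^j$. Replacing $Y$ by $aY$ halves the time parameter and shifts the index of the scales by one.

\begin{lemma}\label{lem:drift}
For $\mu$-almost every $Y$ the following holds.
\begin{enumerate}
\item For all large $r$ and every curve $c$, at most $2^{(1-\kappa)r}$ pairs of integer unit intervals of $[0,2^{r+3}]$ contain times $t,t'$ with $|t-t'|\ge2^r$ and $|c(t)-c(t')|_0\le10$.
\item For every $L$ there is $\eta\in(0,1)$ such that, for every curve $c$ and every $b$ with $|b|_0\le\eta$, some $\tau\in[0,1]$ satisfies
\[
|c(\tau)+b-c(\tau')|_0\ge\eta|b|_0\qquad\text{for all }|\tau'|\le2^L .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a period chart of $\MMM$ on which a triangulation by saddle connections persists. Fix $\Im\omega$ and let $\Re\omega$ vary; the area plays no role. Two surfaces in this family are related by a piecewise affine map which preserves $y$. This map stays uniformly quasiconformal under $a^{-n}$, $n\ge0$. Hence the generic surfaces of the family share the spaces $U_i$ and the functions $\Psi_f$.

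Choose $f_i\in U_{i+1}\setminus U_i$ for $1\le i\le k$. The classes $f_i-\xi_i\Im\omega$, where $\xi_i=\langle\Re\omega,f_i\rangle/\langle\Re\omega,\Im\omega\rangle$, form a basis of $F(Y)$. In the corresponding coordinates we have, on each triangle $\Delta$ of $\widetilde Y$,
\[
\Psi=\Psi_\Delta(y)=\Psi^0_\Delta(y)-y\,\xi ,
\]
where $\Psi_\Delta^0$ does not depend on $\Re\omega$. As $\MMM$ has rank $g$, the map $\Re\omega\mapsto\xi\in\R^k$ is a submersion. We may thus discard null sets of $\xi$.

Fix a small $\eps>0$. Let $\Pi_n\subset\R^k$ be the box with half-sides $2^{-(\lambda_{i+1}-\eps)n}$, so that $|\Pi_n|=2^k2^{-(s-k\eps)n}$. By the H\"older bounds, $12B_{-n}\subset\Pi_n$ for large $n$.

\emph{Proof of 1.} For $y\ne y'$, the set of $\xi$ such that $\Psi_\Delta(y)-\Psi_{\Delta'}(y')\in\Pi_n$ has measure $|y-y'|^{-k}|\Pi_n|$. Up to deck transformations, vertical segments of length one meet finitely many pairs of triangles. By Fubini's theorem and the Borel--Cantelli lemma, for almost every $Y$ there is $n_0$ such that, for $n\ge n_0$ and all curves,
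\[
\int_0^1\!\!\int_0^1|t-t'|^k\,\mathbf 1\big[|c(t)-c(t')|_{-n}\le12\big]\,dt\,dt'\le2^{-(s-2k\eps)n}.
\]
Fix a set of positive measure on which $n_0$ is bounded. For almost every $Y$, this set contains $a^nY$ for some $n\ge r+3$ with $n=r+o(r)$. On $Y$, the pairs in $[0,2^n]^2$ with $|t-t'|\ge2^{r-1}$ and $|c(t)-c(t')|_0\le12$ then have measure at most $2^{(2-s+2k\eps+o(1))r}$. Each pair of intervals counted in the statement contributes $1$ to this measure. Since $2-s\le1-2\kappa$, the claim follows.

\emph{Proof of 2.} Let $\psi$ be plus or minus the $i$-th coordinate of $\Psi$. We first find a regular point $x\in\widetilde Y$ at which $\psi$ has a local maximum and such that
\begin{equation}\label{eq:simple}
\Psi(x')\ne\Psi(x)\qquad\text{whenever }y(x')\ne y(x).
\end{equation}

Let $I,I'$ be disjoint compact intervals of heights in triangles $\Delta,\Delta'$. Let $y_I$ be the lowest point of $I$ where $\psi$ is maximal; it depends only on $\xi_i$. For $y'\in I'$, consider the condition $\Psi_\Delta(y_I)-\Psi_{\Delta'}(y')\in\Pi_n$. Up to sign, the $i$-th coordinate of this difference is a maximum of affine functions of $\xi_i$. Their slopes have the same sign and modulus at least $\operatorname{dist}(I,I')$. So $\xi_i$ is confined to an interval of length comparable to the $i$-th side of $\Pi_n$. Once $\xi_i$ is fixed, the same is true of each other coordinate of $\xi$. The condition therefore holds on a set of $\xi$ of measure $O(|\Pi_n|)$.

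Let $y'$ run over a $2^{-n}$-net of $I'$. Since $2^n|\Pi_n|\to0$, we get $\Psi_\Delta(y_I)\notin\Psi_{\Delta'}(I')$ for almost every $\xi$. We impose this for all pairs of triangles, and for all $I,I'$ whose endpoints are rational or are heights of vertices.

The function $\psi$ is monotone on no vertical segment. Otherwise, by minimality of the horizontal foliation, it would be monotone in the same sense on all of them. Having no drift, it would then be constant, which is impossible. Hence $y_I$ is interior to $I$ for some $\Delta$ and some rational $I$. It is also the lowest maximum on all smaller intervals around it, and \eqref{eq:simple} follows.

By minimality, some compact horizontal segment through the projection of $x$ meets every vertical segment of length one. On its lift through $x$ the map $\Psi$ is constant, and $\psi\le\psi(x)$ on a thin rectangle around this lift. The vertical segments of length at most $2^{L+1}$ issued from the lift stay in a compact set. By \eqref{eq:simple} there is thus $\eta_0>0$ with the following property. For every curve there is $\tau\in[0,1]$ such that each $|\tau'|\le2^L$ satisfies
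\[
\psi(c(\tau'))\le\psi(c(\tau))\qquad\text{or}\qquad|c(\tau')-c(\tau)|_0\ge\eta_0 ,
\]
where $\psi$ is now viewed as a linear form on $F^*$. Given a small $b$, choose among the $2k$ forms $\psi$ the one which is largest on $b$. Then $\psi(b)$ is comparable to $|b|_0$, and either alternative gives the required inequality.
\end{proof}

\subsection{Few translates have a large overlap}

\begin{proposition}\label{prop:generic}
For every $\delta>0$ there is $q$ such that, for $\mu$-almost every $Y$, we have $Z_q(0,n)\le2^{\delta n}$ for all large $n$.
\end{proposition}

\begin{proof}
Fix $\delta'>0$, small in terms of $\delta$ and $k$. All estimates below hold for $n$ large in terms of $Y$, uniformly in the curves $c,c'$. The exponents in them do not depend on $Y$. Scales are integers in $[0,n]$. Put
\[
C_z=\{(t,t')\in[0,2^n]^2:\ |c(t)+z-c'(t')|_0\le1\},
\]
so that $\nu^{0,n}_{c,c'}(z+B_0)=2^{-n}|C_z|$. Let $S_z$ and $S'_z$ be the two projections of $C_z$.

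\emph{Step 1: small sets of times carry little overlap.} Let $E\subset[0,2^n]$ and let $r$ be large. Sum Lemma~\ref{lem:drift}(1) over the dyadic ranges of $|t-t'|\ge 2^r$. This shows that the pairs in $E^2$ with $|c(t)-c(t')|_0\le1$ have measure at most $2^{r+1}|E|+O(2^{n-\kappa r})$. Now apply the Cauchy--Schwarz inequality to the times spent by $c$ and $c'$ in the $B_0$-cells. With $r$ fixed we get $|C_z|=O(2^n)$. With $r=\lfloor\beta n/2\rfloor$ we get, for any fixed $\beta\in(0,1)$,
\begin{equation}\label{eq:small}
|E|\le2^{(1-\beta)n}\ \Longrightarrow\ \big|\{(t,t')\in C_z:\ t\in E\text{ or }t'\in E\}\big|\le2^{(1-\kappa\beta/5)n}.
\end{equation}

\emph{Step 2: most times are isolated at most scales.} Call $t$ \emph{isolated at scale $j$} for $c$ if every $\tau\in[0,2^n]$ with $|c(\tau)-c(t)|_j\le10$ satisfies $|\tau-t|<2^{j+L}$. Call $j$ regular if Lemma~\ref{lem:drift}(1) holds on $a^jY$ for all $r\ge L$. For $L$ large, fewer than $\delta'n/2$ scales are irregular, by the ergodic theorem.

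Suppose that $t$ fails to be isolated at $\delta'n$ scales. At each regular one $j$ there is a return at a time distance in $[2^{j+r},2^{j+r+1}]$, with $r\ge L$. Selecting greedily from the left, we obtain disjoint intervals $[j,j+r)$ of total length at least $\delta'n/2$. For a given $[j,j+r)$, inside each dyadic interval of length $2^{j+r}$, the time $t$ is confined to a proportion $2^{-\kappa r}$ of the dyadic intervals of length $2^j$. A given family of intervals thus accounts for measure at most $2^{n-\kappa\delta'n/2}$. For $L$ large there are at most $2^{\kappa\delta'n/4}$ families. We fix such an $L$. The times which fail to be isolated at $\delta' n$ scales then have measure at most $2^{(1-\kappa\delta'/4)n}$.

Next choose $\eta$, and then $m$, so that all but $\delta'n$ scales $j$ are \emph{rigid}. By this we mean that $j\ge m$, that Lemma~\ref{lem:drift}(2) holds on $a^jY$ with $L$ and $\eta$, and that $B_{j-m}\subset(\eta^2/10)B_j$.

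\emph{Step 3: most points of a set are dense at most scales.} This is the usual estimate for mean porous sets \cite{KR}. For $S\subset[0,2^n]$, call $t\in S$ \emph{dense at scale $j$} if every point of $[t-2^{j+L},t+2^{j+L}]$ is within $2^{j-m}$ of $S$.

Consider the dyadic grid and its translate by $2^{n+L+4}/3$, and put $M=L+m+5$. If $t$ is not dense at scale $j$, then in one of the two grids the interval of length $2^{j+L+4}$ containing $t$ has a descendant, $M$ generations below, which misses $S$. If this happens at $\delta'n$ scales, it happens at $\delta'n/2M$ scales for one grid and one residue of $j$ modulo $M$. Each such scale removes a proportion $2^{-M}$. So these points $t$ have measure $O\big(2^n(1-2^{-M})^{\delta'n/2M}\big)$.

\emph{Step 4: counting large overlaps.} Call $(t,t')\in C_z$ \emph{good at scale $j$} if $j$ is rigid, $t$ and $t'$ are isolated for $c$ and $c'$, and they are dense in $S_z$ and $S'_z$. Call the pair \emph{good} if this holds at all but $5\delta'n$ scales. Let $\eps>0$ be very small. Let $D$ be a maximal set of points $z$ with $|C_z|\ge2^{(1-\eps)n}$ and mutual $|\cdot|_0$-distances greater than $1$. Note that $D\subset3B_n$.

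By Steps 2 and 3 and \eqref{eq:small}, good pairs make up at least half of $C_z$ for each $z\in D$. By \eqref{eq:small} again, their first coordinates have measure at least $2^{(1-6\eps/\kappa)n}$. Hence a single time $t$ belongs to a good pair $(t,t'_z)\in C_z$ for at least $2^{-6\eps n/\kappa}\#D$ values of $z$. Among these keep a subset $D'$ on which the set of good scales is the same. If $\delta'$ and $\eps$ are small, then $\#D\le2^{\delta n/3}\#D'$.

We claim that if $z,z'\in D'$ and $j$ is a good scale, then $b=z'-z$ satisfies $|b|_j\notin[\eta/2,\eta]$. Suppose the contrary. Let $\tau\in[t,t+2^j]$ be given by Lemma~\ref{lem:drift}(2) for $b$ and the curve $c$ recentered at $t$. By density of $t$ in $S_{z'}$, there is $(\tau_1,\tau_1')\in C_{z'}$ with $|\tau_1-\tau|\le2^{j-m}$. Then $|c'(\tau'_1)-c'(t'_z)|_j\le3$, so $|\tau_1'-t'_z|<2^{j+L}$ by isolation. By density of $t'_z$ in $S'_z$, there is $(\tau_2,\tau'_2)\in C_z$ with $|\tau'_2-\tau'_1|\le2^{j-m}$. Altogether
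\[
c(\tau)+b-c(\tau_2)\in4B_{j-m}\subset\tfrac25\eta^2B_j .
\]
In particular $|c(\tau_2)-c(t)|_j\le3$, so $|\tau_2-t|<2^{j+L}$. This contradicts the choice of $\tau$, and the claim is proved.

Let $V_j$ be the least number of subsets of $D'$ of $|\cdot|_j$-diameter less than $\eta/2$ which cover $D'$. Then $V_0=\#D'$ and $V_n=O(1)$. We always have $V_j\le C_kV_{j+1}$, with $C_k$ depending only on $k$. At a good scale the claim gives $V_j\le V_{j+1}$, because $|\cdot|_j\le2|\cdot|_{j+1}$. Therefore $\#D'=O(C_k^{5\delta'n})$, and $\#D\le2^{2\delta n/3}$.

Finally, split the integral defining $I_q$ according to whether $|C_z|\ge2^{(1-\eps)n}$ or not. Since $|C_z|=O(2^n)$, this gives
\[
Z_q(0,n)\le O(2^{2\delta n/3})+2^{n-(q-1)\eps n}.
\]
It suffices to take $q\ge1+1/\eps$.
\end{proof}

\section{From generic surfaces to a given surface}\label{sec:given}

Let $X$ have area one and orbit closure $\MMM$, and let $F\subset H^1_0(X)$ have dimension $k$. Put $Y_j=a^jh_uX$. It is enough to consider $u\in[0,1]$, since $X$ may be replaced by $\pm h_iX$ with $i\in\Z$.

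\subsection{Expansion}

Given an integer $R$, let $u_l$ be the truncation of $u$ after $l$ digits in base $4^R$, and put $X_l=a^{lR}h_{u_l}X$. Then $Y_{lR}=h_vX_l$, where $v$ is uniform in $[0,1]$ conditionally on $u_l$. Let $w\ne0$ lie in a nontrivial summand $E$ of some $\bigwedge^iH^1$. For $\eps>0$, we say that step $l$ \emph{expands} $w$ if
\[
\|w\|_{X_{l+1}}\ge2^{(\lambda(E)-2\eps)R}\|w\|_{X_l}.
\]

\begin{lemma}\label{lem:expansion}
Let $\eps>0$ and let $R$ be large enough. For each $n$ and each $l\le n$, select at most $N_0$ such vectors as a function of $u_l$. Call step $l$ \emph{successful} if it expands all of them. Then for almost every $u$, uniformly in $[l_1,l_2]\subset[0,n]$, at most $(N_0+1)\eps(l_2-l_1)+o(n)$ steps in $[l_1,l_2]$ are unsuccessful.
\end{lemma}

\begin{proof}
For $\mu$-almost every $Y$, almost all the surfaces $h_vY$ are generic. Take unit vectors $w_R\in E$ at $Y$, and average the points $g_th_v(Y,[w_R])$ over $|v|\le1$ and $0\le t\le R\log2$. Any limit of these measures as $R\to\infty$ satisfies the hypotheses of Theorem~\ref{thm:exponents}(5). Integrating the logarithmic derivative of the norm, we see that the mean over $v$ of $R^{-1}\log_2\|w_R\|_{a^Rh_vY}$ tends to $\lambda(E)$. This quantity is bounded, and its upper limit is at most $\lambda(E)$ for almost every $v$. So it converges to $\lambda(E)$ in measure, whatever the choice of the $w_R$.

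Consequently, for large $R$, the open set $\mathcal U$ of those $Y$ such that
\[
\big|\{v\in[-1,1]:\ \|w\|_{a^Rh_vY}\le2^{(\lambda(E)-\eps)R}\|w\|_Y\}\big|<\eps\quad\text{for all $E$ and all $w\in E\setminus\{0\}$}
\]
has measure greater than $1-\eps$. The condition that $h_{[0,1]}X_l$ meets $\mathcal U$ depends only on $u_l$. When it holds, step $l$ is unsuccessful with conditional probability at most $N_0\eps$. By Azuma's inequality and the Borel--Cantelli lemma, for large $n$ these failures number at most $N_0\eps(l_2-l_1)+n^{2/3}$ in every interval. For the remaining $l$ we have $Y_{lR}\notin\mathcal U$. By equidistribution there are at most $\eps(l_2-l_1)+o(n)$ of them.
\end{proof}

\begin{lemma}\label{lem:equi}
For almost every $u$, the pairs $(Y_j,F)$ equidistribute in the Grassmann bundle towards the image of $\mu$ under $Y\mapsto(Y,F(Y))$.
\end{lemma}

\begin{proof}
As $k\le g-1$, a volume element of $F$ pairs nontrivially with some isotropic $k$-vector of $H^1_0$. So it has a nonzero component in the primitive part of $\bigwedge^kH^1_0$, whose top exponent is $s$. By Lemma~\ref{lem:expansion}, the volume of $F$ grows with exponent at least $s$.

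A limit of the empirical measures is $a$-invariant and projects to $\mu$. For almost every point of it, the forward and backward volume exponents agree and are at most $s$. Their mean is at least $s$, so they equal $s$. By simplicity of the spectrum, $F(Y)$ is the only $k$-plane of $H^1_0(Y)$ whose volume decays in the past with exponent $s$.
\end{proof}

Let $D_j\subset F^*$ be the unit ball dual to $\|\cdot\|_{Y_j}$. For $\eps>0$ and $R$ large, Lemma~\ref{lem:equi} gives
\begin{equation}\label{eq:window}
2^{(\lambda_{k+1}-\eps)R}D_j\subset D_{j+R}\quad\text{for $j$ outside a set of upper density at most $\eps$.}
\end{equation}
It follows that
\begin{equation}\label{eq:inradius}
2^{(\lambda_{k+1}-o(1))j}D_0\subset D_j .
\end{equation}

\subsection{Overlaps}

We now use the primitive $\Psi=\Theta_X$ and the curves of the vertical flow of $h_uX$. For $j\ge0$, the scale $B_j$ is the closed convex hull of $D_0,\dots,D_j$ and of all $\pm c(t)$ with $|t|\le2^j$. Let $K_j$ be the least number such that $B_j\subset K_jD_j$. Then $K_{j+1}\le4K_j$.

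If $Y_j$ lies in a compact set $\KKK$, then
\begin{equation}\label{eq:osc}
\text{the oscillation of $\Psi-\Theta_{Y_j}$ lies in $C(\KKK)B_j$.}
\end{equation}
Indeed, this difference is a function on $Y_j$. Any two points of $Y_j$ are joined by a bounded number of vertical and horizontal segments of length at most one. On the vertical ones $\Psi$ varies within $B_j$. The horizontal ones have length at most one in $X$, so there $\Psi$ varies within a bounded multiple of $D_0$.

\begin{lemma}\label{lem:tight}
For almost every $u$, the upper density of $\{j:K_j>K\}$ tends to $0$ as $K\to\infty$. In particular $K_j=2^{o(j)}$.
\end{lemma}

\begin{proof}
Choose $\KKK$ containing $Y_j$ for $j$ outside a set of upper density $\eps$, and then choose $R$ large. If $Y_j\in\KKK$, then \eqref{eq:osc} gives $B_{j+R}\subset C(\KKK)(2^RD_j+B_j)$. If \eqref{eq:window} also holds, we get
\[
K_{j+R}\le\max\big(K',\,2^{-\lambda_{k+1}R/2}K_j\big),\qquad K'=K'(\KKK,R).
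\]
For the other $j$ we have $K_{j+R}\le4^RK_j$. Follow $\log\max(K_j,K')$ along the progressions of step $R$. Its total decrease exceeds its total increase by at most a constant. So the $j$ with $K_j>2^RK'$ have upper density $O(\eps)$. The last assertion follows from $K_{j+1}\le4K_j$.
\end{proof}

\begin{proposition}\label{prop:given}
For every $\delta>0$ there is $q$ such that, for almost every $u$,
\[
Z_q(i,j)\le2^{\delta(j-i)+o(j)}\qquad\text{uniformly in }0\le i\le j .
\]
\end{proposition}

\begin{proof}
Take $q$ from Proposition~\ref{prop:generic} for $\delta/2$, and let $\eps>0$. Choose $K$ and $\KKK$ such that $K_j\le K$ and $Y_j\in\KKK$ for $j$ outside a set of upper density $\eps$. Increase $K$, and then take $R$ large, so that the generic surfaces $Y$ with the following properties have measure at least $1-\eps$. Here the notation is that of Section~\ref{sec:generic}.
\begin{itemize}
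\item The body $KB_0(Y)$ contains the dual Hodge ball of $F(Y)$. It also contains the oscillation of the difference between $\Theta_Y$ and the primitive of Section~\ref{sec:generic}.
\item We have $Z_q(0,R)\le2^{\delta R/2}$ on $Y$.
\end{itemize}
Such a $Y$ has no vertical saddle connection. Hence each vertical segment of length $2^R$ on a sufficiently close surface is close to a nonsingular vertical segment of $Y$.

Suppose that $K_j\le K$, that $Y_j\in\KKK$, and that $(Y_j,F)$ is close enough to $(Y,F(Y))$. Identify $F$ with $F(Y)$ by a map close to the identity. By \eqref{eq:osc} and the continuity of harmonic forms, each curve of $h_uX$ on $[0,2^{j+R}]$ is, after rescaling time, within $CB_0(Y)$ of a curve of $Y$. Moreover $B_j\subset CB_0(Y)$. The constant $C$ depends on $K$ and $\KKK$ but not on $R$. By \eqref{eq:cells}, $Z_q(j,j+R)\le C'2^{\delta R/2}$, with $C'$ independent of $R$.

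By Lemma~\ref{lem:equi}, this bound holds for $j$ outside a set of upper density $2\eps$. Apply Lemma~\ref{lem:submult} along the progression of step $R$ which contains the fewest exceptions. For $R$ large we obtain $Z_q(i,j)\le2^{\delta(j-i)+O(q\eps j)+O(qR)}$ for large $j$. As $\eps$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Separation of integer classes}

This is the only place where the Diophantine condition is used.

\begin{proposition}\label{prop:separation}
Let $X$ be Diophantine, $f\in H^1_0(X)\setminus\{0\}$ and $\beta\in(0,1)$. There is $\eta_0>0$ such that, for almost every $u$ and all large $n$, with $j=\lfloor(1-\beta)n\rfloor$,
\[
\|\gamma\|_{Y_n}+\frac{|\langle f,\gamma\rangle|}{\|f\|_{Y_j}}\ge2^{\eta_0n}\qquad\text{for all }\gamma\in H_1(X;\Z)\setminus\{0\}.
\]
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:expansion} twice, in the following way. Suppose that a quantity $L_l$ increases by at most $CR$ at each step. Suppose also that it decreases by at least $cR$ at each successful step with $L_l\ge L^*$. If $\eps$ is small in terms of $c$, $C$ and $N_0$, then
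\begin{equation}\label{eq:driftdown}
L_{l_2}\le\max\big(L^*,\ L_{l_1}-cR(l_2-l_1)/2\big)+o(n),
\end{equation}
as one sees by considering the last $l$ with $L_l<L^*$. Below, $c$, $C$ and $N_0$ depend only on $\MMM$. Up to bounded factors we may assume that $R$ divides $j$ and $n$, and replace $Y_{lR}$ by $X_l$. Put $J=2^{2\eta_0n}$.

\emph{An inequality between covolumes.} We work in $H^1\oplus\R=\TTT\oplus H_0^1\oplus\R$, with the trivial action on $\R$. Let $W$ be a discrete subgroup of rank $i$, and let $v$ be the wedge of a basis, so that $\|W\|=\|v\|$. Write $v=v^0+v^+$, where $v^0$ is the component in the trivial summands. The norm of $v^0$ is constant along the orbit. Put $\vartheta(W)=\|v^+\|/\|v\|$.

As a function on the Grassmannian, $\vartheta$ vanishes exactly at the invariant subspaces, which are the sums of some of $\TTT$, $H^1_0$ and $\R$. These have distinct dimensions because $g\ge3$. The three summands are pairwise non-isomorphic, so the tangent space of the Grassmannian at an invariant subspace has no invariant vector. Hence $\vartheta$ is comparable near such a subspace to the distance from it. For $W,W'$ of the same rank in a common lattice and with distinct spans, it follows that
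\begin{equation}\label{eq:submod}
\|W\cap W'\|\,\|W+W'\|\le C\max\big(\vartheta(W),\vartheta(W')\big)\,\|W\|\,\|W'\| .
\end{equation}
Indeed, the ratio of the left side to $\|W\|\|W'\|$ is at most the sine of the largest angle between the two spans.

\emph{First phase, from time $0$ to time $j$.} Consider the primitive rank two sublattices of $H^1(X;\Z)$ with $\|v^0\|\le J^3$. Let $L_l$ be the maximum of $0$ and of their values $-\log_2\|v^+\|_{X_l}$. Since $X$ is Diophantine, $L_0=O(\log J)$.

Up to time $n$ all sublattices have covolume at least $2^{-o(n)}$. By \eqref{eq:submod}, at most one of the lattices considered has $\|v^+\|\le J^{-4}$ at any given time. At each step select the largest irreducible component of $v^+$ for a lattice realising $L_l$. Then \eqref{eq:driftdown} applies with $L^*=5\log_2J$. So at time $j$ all these lattices satisfy
\begin{equation}\label{eq:phase1}
\|v^+\|\ge J^{-C_1},
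\end{equation}
where $C_1$ depends only on $X$.

\emph{Second phase, from time $j$ to time $n$.} Let $\Gamma\subset H^1\oplus\R$ be the set of vectors $(\gamma,\langle f,\gamma\rangle/\|f\|_{X_{j/R}})$ with $\gamma$ integral. It depends only on $u_{j/R}$. Put $\chi_i=i(4g-i)$. For primitive $W\subset\Gamma$ of rank $i\ge1$ with $\|v^0\|\le J^i$, define
\[
\varphi(W)=J^{-i}\|v^+\|^{1/2}\max(\|v^0\|,\|v^+\|)^{1/2},\qquad
\alpha=\max\Big(1,\ \max_W\varphi(W)^{-1/\chi_i}\Big).
\]
The number $\varphi(W)$ is comparable to $J^{-i}\|W\|\vartheta(W)^{1/2}$. Every subgroup of $\Gamma$, of any rank $i\ge0$, satisfies
\begin{equation}\label{eq:alpha}
J^{-i}\|W\|\ge\alpha^{-\chi_i}.
\end{equation}

At time $j$, the group $\Gamma$ lies in the graph of a unit linear form which vanishes on $\TTT$. No subspace of this graph is close to a subspace containing $\R$ or $H_0^1$. So $\vartheta(W)$ can be small only if $W$ is close to $\TTT$, and then \eqref{eq:phase1} applies to the projection of $W$ to $H^1$. Hence $\alpha\le J^{C_2}$ at time $j$, where $C_2$ depends only on $X$.

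Call $W$ \emph{active} if $\varphi(W)\le A\alpha^{-\chi_i}$. Here $A=A(R)$ is so large that the inactive lattices contribute at most $2^{-R}\alpha$ to the maximum after one step. We claim that if $\alpha$ is large in terms of $A$, there are at most $2\chi_i+2$ active lattices of rank $i$.

An active lattice has $\|W\|\le2J^i$, so $\vartheta(W)$ lies between a constant times $\alpha^{-2\chi_i}$ and $1$. If the claim fails, two active lattices satisfy $\vartheta(W)\le\vartheta(W')\le\alpha\vartheta(W)$. Since $\chi_{i-r}+\chi_{i+r}=2\chi_i-2r^2$, the inequalities \eqref{eq:submod} and \eqref{eq:alpha} give
\[
\alpha^{-2\chi_i+2}\le C\varphi(W)\varphi(W')\,\alpha^{1/2}\le CA^2\alpha^{-2\chi_i+1/2}.
\]
This is false for large $\alpha$, which proves the claim.

When $\alpha$ is that large, select the largest irreducible component of $v^+$ for each active $W$. A successful step multiplies each active $\varphi(W)$ by at least $2^{\lambda_2R/4}$. So \eqref{eq:driftdown} applies to $\log_2\alpha$, with $L^*$ independent of $n$. If $\eta_0$ is small in terms of $\beta$ and $C_2$, we obtain $\alpha=2^{o(n)}$ at time $n$. The proposition follows from \eqref{eq:alpha} with $i=1$.
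\end{proof}

\section{The rate of escape}\label{sec:escape}

We now prove Theorem~\ref{thm:surface}.

\subsection{Lower bound}

Let $F$ be the span of $f_1,\dots,f_k$, and keep the notation of Section~\ref{sec:given}. Fix $\beta\in(0,1/4)$, and take $\eta_0$ from Proposition~\ref{prop:separation} applied to $f_1$. Put $\eta=\min(\eta_0/4,\beta/2)$ and $\delta=\eta/4$. Take $q$ from Proposition~\ref{prop:given} and put $\eps_1=\delta/q$. Let $\eps>0$ be much smaller than all these numbers. We use three scales,
\[
j=\lfloor(1-\beta)n\rfloor\ <\ m=\lfloor(1-\eta)n\rfloor\ <\ n .
\]
Call $u$ \emph{$n$-good} if the inequality of Proposition~\ref{prop:separation} holds and
\[
\sys(Y_m)\ge2^{-\eps n},\qquad K_j\le2^{\eps n},\qquad Z_q(j,m)\le2^{\delta n},\qquad Z_q(m,n)\le2^{2\delta\eta n}.
\]
Almost every $u$ is $n$-good for all large $n$.

Let $I,I'\subset[0,2^n]$ be dyadic intervals of length $2^m$ at distance at least $2^{n-3}$ from each other. Call the pair \emph{heavy} for a curve $c$ if
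\[
\big|\{(t,t')\in I\times I':\ |c(t')-c(t)|_j\le2\}\big|\ge2^{m+j-\eps_1n}.
\]

\begin{lemma}\label{lem:heavy}
For large $n$, the $n$-good $u$ for which some curve has a heavy pair have measure at most $2^{-\eta n/4}$.
\end{lemma}

\begin{proof}
We write $\mathsf E$ for factors $2^{O(\eps n)}$, where the implied constant may depend on $q$. Cut $[0,1]$ into intervals of length $4^{-m}$, and consider one which contains an $n$-good point $u_*$. Let $S=a^mh_{u_*}X$, and let $B_*$ be the scale $B_j$ of $u_*$.

Let $u=u_*+4^{-m}v$ be any $n$-good point of the interval. Its trajectories have direction $(-v,1)$ in $S$, with $|v|\le1$. Its scale $B_j$ lies in $\mathsf EB_*$, because the two Hodge norms at time $j$ are comparable.

Cover $S$ by $\mathsf E$ squares with horizontal and vertical sides, of size comparable to $2^{-\eps n}$, with no singular point in their interiors. We do this so that every regular segment of length at most $2$ splits into $\mathsf E$ pieces, each contained in a square. Join each square to a base point by a path of length at most $\mathsf E$. For each square $Q$, choose a curve $c_Q$ of $u_*$ which starts on the bottom side of $Q$. Horizontal segments of $Q$ are short in $X$. So on a lift of $Q$, the map $\Psi$ equals a constant plus $c_Q(\text{height})$, up to a bounded multiple of $B_*$; heights are measured in $X$.

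Suppose that $u$ has a heavy pair. Split $I$ and $I'$ according to the squares, and keep the pair of pieces which contributes most. These pieces lie in squares $Q$ and $Q'$. Close up the trajectory between them through the base point, and let $\gamma$ be the resulting integer class. Then $\|\gamma\|_S\le\mathsf E2^{\eta n}$, and
\begin{equation}\label{eq:hol}
\text{the holonomy of $\gamma$ in $S$ is within $\mathsf E$ of $\ell\,(-v,1)$, for some $|\ell|\ge2^{\eta n-3}$.}
\end{equation}
On the two pieces, $c(t')-c(t)$ equals $\langle\cdot,\gamma\rangle+c_{Q'}-c_Q$ up to a bounded multiple of $B_*$. Heaviness therefore gives
\[
\nu^{j,m}_{c_Q,c_{Q'}}\big(-\langle\cdot,\gamma\rangle+\mathsf EB_*\big)\ge\mathsf E^{-1}2^{-\eps_1n}.
\]
Thus $-\langle\cdot,\gamma\rangle$ is within $\mathsf EB_*$ of a $B_*$-cell of mass at least $\mathsf E^{-1}2^{-\eps_1n}$. By \eqref{eq:cells} and the bound on $Z_q(j,m)$ at $u_*$, there are at most $\mathsf E2^{\delta n+q\eps_1n}=\mathsf E2^{2\delta n}$ choices for $Q$, $Q'$ and this cell. These choices do not depend on $u$.

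Two classes $\gamma,\gamma'$ which lead to the same choice satisfy, at $u_*$,
\[
\|\gamma-\gamma'\|_{Y_n}\le\mathsf E2^{2\eta n},\qquad |\langle f_1,\gamma-\gamma'\rangle|\le\mathsf E\|f_1\|_{Y_j}.
\]
They are equal by Proposition~\ref{prop:separation}. So at most $\mathsf E2^{2\delta n}$ classes occur. By \eqref{eq:hol}, each confines $v$ to an interval of length $\mathsf E2^{-\eta n}$. The proportion of exceptional $u$ in our interval is therefore at most $\mathsf E2^{-\eta n/2}$.
\end{proof}

By the Borel--Cantelli lemma, for almost every $u$ and all large $n$, the point $u$ is $n$-good and has no heavy pair. Let $c$ be a curve. The number of pairs $(I,I')$ containing times with $|c(t')-c(t)|_j\le2$ is at most
\[
2^{n-m}\nu^{m,n}_{c,c}(4B_m)\le C2^{n-m}Z_q(m,n)^{1/q}\le C2^{n-m+2\eta\eps_1n}.
\]
Since none of them is heavy and $\eta\le1/8$, we get
\[
\big|\{(t,t')\in[0,2^n]^2:\ t'-t\ge2^{n-2},\ |c(t')-c(t)|_j\le2\}\big|\le2^{n+j-\eps_1n/2}.
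\]
Let $c_x$ be the curve issued from $x$, and integrate this inequality over $x\in X$. As the flow preserves area,
\[
\int_X\big|\{T\in[2^{n-2},2^{n-1}]:\ |c_x(T)|_j\le2\}\big|\,dx\le2^{j+1-\eps_1n/2}.
\]
If $c_x(T)\in B_j$ for some $T\in[2^{n-2},2^{n-1}]$, the integrand is at least $2^j$. Such points $x$ have measure at most $2^{1-\eps_1n/2}$, which is summable. So for almost every $x$ and all large $n$, we have $c_x(T)\notin D_j$ for every $T\in[2^{n-2},2^{n-1}]$. By \eqref{eq:inradius},
\[
\liminf_{T\to\infty}\frac{\log|c_x(T)|}{\log T}\ge(1-\beta)\lambda_{k+1}.
\]
The vector $c_x(T)$ differs from the pairing of $(f_1,\dots,f_k)$ with the closed-up trajectory by a bounded amount. Letting $\beta\to0$ proves the lower bound.

\subsection{Upper bound}

We use \cite[Theorem 2]{DHL}. On a Birkhoff and Oseledets generic surface, it states that the upper limit of $\log|\langle f,\gamma_T(x)\rangle|/\log T$ equals the Lyapunov exponent of the class $f$ when this exponent is positive, and is at most $0$ otherwise. By Lemma~\ref{lem:expansion}, each $f_i$ has exponent $\lambda_2$ in almost every direction. This gives the upper limit in Theorem~\ref{thm:surface}.

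Assume now that $\lambda_2+\dots+\lambda_k<1$, and fix a generic direction. Choose a basis $f'_1,\dots,f'_d$ of the span of $f$ adapted to the Oseledets filtration. Then $f'_i$ has exponent at most $\lambda_{i+1}$ for $i<k$, and at most $\lambda_{k+1}$ for $i\ge k$. Let $c_x(T)\in\R^{k-1}$ now denote the integral of the harmonic representatives of $f'_1,\dots,f'_{k-1}$ along the trajectory. Up to time $T$, it stays in a union of $o(T)$ unit cubes.

We conclude by a known pigeonhole argument (see \cite{ChCo}). Suppose that, for some $T_0$, the set of $x$ with $|c_x(T)|\ge1$ for all $T\ge T_0$ has positive measure. By ergodicity, a typical trajectory visits this set before time $T$ at linearly many times which are $T_0$ apart. The corresponding values of $c_x$ are $1$-separated, which is impossible in $o(T)$ cubes. Hence for almost every $x$ there are arbitrarily large $T$ with $|c_x(T)|<1$. At these times $|\langle f,\gamma^\theta_T(x)\rangle|\le T^{\lambda_{k+1}+o(1)}$. This completes the proof of Theorem~\ref{thm:surface}. \qed

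\subsection{A remark on the Diophantine condition}\label{sec:baire}

Let $c_x(T)$ be the integral along the trajectory of all the harmonic forms of $H_0^1(X)$, measured in the dual Hodge norm. Consider the surfaces such that, for almost every $(\theta,x)$, there are arbitrarily large $T$ with $|c_x(T)|<1$.

They form a $G_\delta$ set. Indeed, for each $r$ it is an open condition that such a $T>r$ exists for a proportion of $(\theta,x)$ greater than $1-1/r$. This set contains every square-tiled surface made of a single cylinder, because the core of that cylinder is annihilated by $H^1_0$ and the criterion of \cite{AH} applies. Such surfaces are dense in every component of a stratum \cite{KZ}.

The surfaces with dense orbit also form a dense $G_\delta$ set. So for a Baire-generic surface of a stratum, which has full rank, the lower limit in Theorem~\ref{thm:surface} is at most $0$. The theorem therefore fails without a Diophantine hypothesis.

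\end{document}
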